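# A near-optimal Goldreich–Levin algorithm in every degree and every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime $p$ and a degree $d$. Given query access to a bounded function on $\mathbb F_p^n$, we find a polynomial phase of degree at most $d$ whose correlation with the function is within $\varepsilon$ of the best possible. The algorithm makes $\widetilde O(n^d)$ queries and takes time $\widetilde O(n^{2d})$, with quasipolynomial dependence on $1/\varepsilon$. It handles both classical and non-classical polynomials. We obtain near-optimal decoding of Reed–Muller codes of every fixed order at every noise rate, and an algorithmic inverse theorem for every Gowers norm on $\mathbb F_p^n$. Previously, Goldreich–Levin algorithms were known only for $d\le3$, and near-optimal ones only for $d\le2$.

## 1. Introduction

Write $\mathrm e(t)=e^{2\pi\sqrt{-1}\,t}$ and $\langle f,g\rangle=\mathbb E_x f(x)\overline{g(x)}$. Logarithms are to base 2.

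A *classical phase* of degree at most $d$ is a function $\mathrm e(P/p)$, where $P\in\mathbb F_p[x_1,\dots,x_n]$ has degree at most $d$. A *non-classical phase* of degree at most $d$ is a function $\mathrm e(P)$, where all $(d+1)$-fold differences of $P:\mathbb F_p^n\to\mathbb R/\mathbb Z$ vanish.

The *higher-order Goldreich–Levin problem* is the following. Given query access to a function that correlates with some phase of degree at most $d$, find a correlating phase in time polynomial in $n$. In coding terms, this is self-correction of Reed–Muller codes beyond the list-decoding radius.

### 1.1 Previous results

Let $\mathrm{opt}$ denote the best correlation.

- **Degree 1.** This is the Goldreich–Levin algorithm [GL].
- **Degree 2, $p=2$.** Tulsiani and Wolf [TW] gave the first algorithm. Briët and Castro-Silva [BC] achieve $\mathrm{opt}-\varepsilon$ in time $\widetilde O(n^3)(1/\varepsilon)^{O(\log(1/\varepsilon))}$; see also [CBADG, Theorem 1.5]. Arunachalam, Dutt, Grewal and Gupte [ADGG] achieve $\mathrm{opt}^{O(1)}$ in time $\mathrm{poly}(n,1/\mathrm{opt})$.
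- **Degree 3.** Following partial results of Hatami and Tulsiani [HT], Kim, Li and Tidor [KLT] achieve correlation $1/\exp(\mathrm{quasipoly}(1/\mathrm{opt}))$.
- **Degree at least 4.** Binary Reed–Muller codes can be locally list decoded to radius $2^{-d}-\varepsilon$ [GKZ]. Decoding at larger radii is possible if the received word is itself a polynomial of bounded degree [BHT]. To my knowledge, no $\mathrm{poly}(n)$-time algorithm for general inputs was known, even when $\mathrm{opt}$ is a small constant and any constant output correlation is accepted.

Kim, Li and Tidor expected that an algorithm in higher degree would be very difficult to obtain without also proving a quantitative Gowers inverse theorem. They wrote that the case $p=2$ "seems out of reach of the current techniques".

### 1.2 New results

Fix any prime $p$ and any $d\ge1$. For $\varepsilon,\delta\in(0,1/2]$ put
$$K=\exp\!\big(C\log^C(1/\varepsilon)\big)\,\log^C(2n/\delta),$$
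where $C=C(p,d)$ is sufficiently large. Time counts arithmetic operations and memory accesses at unit cost. Polynomials are output by their coefficients.

**Theorem 1.** *Let $\mathcal C$ be either the classical or the non-classical phases of degree at most $d$. Given query access to $f:\mathbb F_p^n\to\mathbb C$ with $|f|\le1$, a randomized algorithm outputs $\varphi\in\mathcal C$ such that, with probability at least $1-\delta$,*
$$|\langle f,\varphi\rangle|\ \ge\ \max_{\psi\in\mathcal C}|\langle f,\psi\rangle|-\varepsilon .$$
*It makes at most $Kn^d$ queries and takes time at most $Kn^{2d}$.*

**Theorem 2.** *Given query access to any $w:\mathbb F_p^n\to\mathbb F_p$, an algorithm with the same bounds outputs a polynomial $Q$ of degree at most $d$ such that, with probability at least $1-\delta$,*
$$\Pr_x[w(x)\ne Q(x)]\ \le\ \min_{\deg P\le d}\ \Pr_x[w(x)\ne P(x)]+\varepsilon .$$

The exponent $d$ in the query bound is optimal. Indeed, if $w$ is a codeword and $\varepsilon<2^{-d}$, the algorithm must identify $w$ among at least $p^{\binom nd}$ possibilities.

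**Corollary 3.**

*(a) Within the same bounds one can compute a decomposition $f=\sum_{j\le m}c_j\varphi_j+h$ with $\varphi_j\in\mathcal C$, $m=O(\varepsilon^{-2})$, $\sum_j|c_j|=O(1/\varepsilon)$, and $|\langle h,\psi\rangle|\le\varepsilon$ for all $\psi\in\mathcal C$.*

*(b) Suppose every 1-bounded $f$ with $\|f\|_{U^{d+1}}\ge\gamma$ has correlation at least $\eta$ with a member of $\mathcal C$. For any such $f$, one can find a member with correlation at least $\eta/2$, within the bounds above for $\varepsilon=\eta/2$.*

Part (b) makes the known inverse theorems algorithmic:

- For all $p$ and $d$, Tao and Ziegler [TZ] give some $\eta=\eta(p,d,\gamma)>0$ for non-classical phases.
- For $p\ge d+1$, Milićević [M2] gives $\eta=\exp(-\log^{O(1)}(2/\gamma))$ for classical phases.
- For $d=3$ and all $p$, Green and Peluse [GP] give $\eta\gg\gamma^{O(1)}$ for non-classical phases.

In the last two cases our running time is quasipolynomial in $1/\gamma$.

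Theorems 1 and 2 use no Gowers inverse theorem. Their one deep input is the polynomial bound on partition rank in terms of analytic rank [J, M1]. We do not improve the running times known for $d\le 2$ over $\mathbb F_2$. Polynomial dependence on $1/\varepsilon$ in Theorem 1 remains open, as far as I know, even for $d=2$.

### 1.3 Method

Our method resembles Peng's approach to learning from ambiguous observations [P]. When an observation has too many explanations to enumerate, Peng peels off structured pieces until every explanation overlaps one of them. A structure theorem upgrades that overlap to a global description. This gives a short list with a *serving entry* for each explanation, and fresh samples select the output.

Here the explanations are the polynomials that correlate with $f$, and $Q$ serves $P$ if $P-Q$ has low rank. Given a serving entry, the remaining unknowns are a few polynomials of lower degree. Three further ideas turn this into an algorithm.

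1. We optimize an arbitrary score of a *tuple* of polynomials. This problem reduces to itself in lower degree.
2. We build the serving list one variable at a time. Adding a variable raises the rank slightly, and peeling afresh resets it. This is a form of iterative compression [RSV].
3. We work with integer-valued polynomials on $\mathbb Z^n$. For these we prove a bias–rank theorem with polylogarithmic bounds in every characteristic. A random translate of the box $\{0,\dots,p-1\}^n$ takes us back to $\mathbb F_p^n$.

## 2. Integer-valued polynomials

Let $\mathcal P_d=\mathcal P_d(n)$ be the group of rational polynomials of degree at most $d$ that are integer-valued on $\mathbb Z^n$. Put $\Delta_hP(x)=P(x+h)-P(x)$. The members of $\mathcal P_d$ are exactly the sums
$$P(x)=\sum_{|a|\le d}c_a\binom xa,\qquad \binom xa=\prod_i\binom{x_i}{a_i},\qquad c_a\in\mathbb Z .$$
The *Newton coefficient* $c_a=\Delta^aP(0)$ is an integer combination of values of $P$. We store polynomials modulo $q$ by their Newton coefficients modulo $q$. One evaluation then costs $O(n^d)$.

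Throughout, $q$ is a power of $p$ and $q^+=qp^d$. Implied constants may depend on $p,d,q$. Averages of periodic functions on $\mathbb Z^n$ are taken over a full period. We use four elementary facts.

**(F1)** If $P\in\mathcal P_d$, then $P(x)\bmod q$ depends only on $x\bmod q^+$. This holds because $d!\,P$ has integer coefficients and the power of $p$ in $d!$ is at most $p^d$.

**(F2)** For $P$ of degree at most $\nu$, define the *top form*
$$D^\nu P(h_1,\dots,h_\nu)=\Delta_{h_1}\cdots\Delta_{h_\nu}P .$$
It is symmetric and multilinear, and equals the coefficient of $t_1\cdots t_\nu$ in $P(\sum_i t_ih_i)$. Its values on tuples of standard basis vectors are the coefficients $c_a$ with $|a|=\nu$. Hence every symmetric $\nu$-linear form on $\mathbb F_p^n$ equals $D^\nu P\bmod p$ for some $P\in\mathcal P_\nu$.

**(F3)** Let $U$ be a periodic map from $\mathbb Z^n$ to an abelian group, all of whose $(d+1)$-fold differences vanish. If $U$ is not identically zero, then $\Pr_x[U(x)\neq0]\ge2^{-d}$. This is clear for constant $U$. Otherwise choose $h$ with $\Delta_hU\not\equiv0$ and induct, using $\Pr[\Delta_hU\ne0]\le2\Pr[U\ne0]$.

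**(F4)** For a rational polynomial $P$ of degree at most $d$, applying Cauchy–Schwarz $d$ times gives
$$|\mathbb E_x\,\mathrm e(P(x))|^{2^d}\le\mathbb E_{h_1,\dots,h_d}\,\mathrm e\big(D^dP(h_1,\dots,h_d)\big).$$

## 3. Biased polynomials have low rank

Fix $d\ge1$. A polynomial is *basic* if it has one of the forms

- $AA'$, where $A\in\mathcal P_\nu$, $A'\in\mathcal P_{d-\nu}$ and $1\le\nu<d$;
- $\binom A\ell$, where $\ell\ge2$ divides $d$ and $A\in\mathcal P_{d/\ell}$.

Basic polynomials lie in $\mathcal P_d$. There are none when $d=1$.

For $S\in\mathcal P_d$, write $\operatorname{rk}_q(S)\le s$ if $S$ is pointwise congruent modulo $q$ to a sum of at most $s$ basic polynomials and one member of $\mathcal P_{d-1}$. The binomial terms play the role of the symmetric powers in [TZ].

**Theorem 4.** *There is $C=C(p,d,q)$ with the following property. If $S\in\mathcal P_d$, $0<\beta\le1/2$ and $|\mathbb E\,\mathrm e(S/q)|\ge\beta$, then $\operatorname{rk}_q(S)\le C\log^C(1/\beta)$.*

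Let $V=\mathbb F_p^n$, and assume $d\ge2$ until the end of Lemma 7. The *partition rank* of a $d$-linear form $T$ on $V$ is the least $r$ for which
$$T(x_1,\dots,x_d)=\sum_{j=1}^rA_j(x_{I_j})\,A'_j(x_{[d]\setminus I_j}),\tag{1}$$
with $A_j,A_j'$ multilinear and $\emptyset\ne I_j\subsetneq[d]$. Its *bias* is
$$\Pr_{x_1,\dots,x_{d-1}}[T(x_1,\dots,x_{d-1},\cdot)=0].$$
We use the following published result.

**Theorem (Janzer [J], Milićević [M1]).** *A $d$-linear form over $\mathbb F_p$ with bias at least $\beta\in(0,1/2]$ has partition rank at most $C\log^C(1/\beta)$, where $C=C(p,d)$.*

The forms in (1) need not be symmetric, and in small characteristic we cannot symmetrize by averaging. The next three lemmas deal with this.

The *arity* of a form is its number of arguments. A *contraction* of a symmetric form is obtained by fixing some of its arguments, possibly none. Contractions are symmetric.

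Let $\mathcal G$ be a set of symmetric forms. A *$\mathcal G$-monomial* on a finite index set is a partition of that set together with a label $g_I\in\mathcal G$ of arity $|I|$ for each block $I$. It represents the form $\prod_Ig_I(x_I)$. A form is *generated by* $\mathcal G$ if it is a linear combination of such forms. We call $\mathcal G$ *free* if, for each $1\le D\le d$, no nontrivial linear combination of the $\mathcal G$-monomials on $[D]$ represents zero.

The first lemma uses Draisma's method of differentiating a minimal equation [D, BDE].

**Lemma 5.** *Let $T$ be a symmetric $d$-linear form of partition rank at most $r$, where $r\ge1$. There is $U\subseteq V$ with $|U|=O(r\log 2r)$ such that $T$ is generated by its contractions of arities $1,\dots,d-1$ by vectors from $U$.*

*Proof.* Put $m=16r$ and $N=2rm^{d-1}$, so that $m^d=8N$. For $b\in[d]$ and $i\in[m]$, let $u_{b,i}$ be a vector of $n$ indeterminates. For $\mathbf i\in[m]^d$ put
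$$z_{\mathbf i}(u)=T(u_{1,i_1},\dots,u_{d,i_d}).$$
By (1), these $8N$ polynomials are quadratic expressions in at most $N$ polynomials, namely the values of the $A_j$ and $A_j'$ on the vectors $u_{b,i}$.

There are $\binom{9N}N\ge9^N$ monomials of degree at most $N$ in $8N$ variables. After substituting $z(u)$, they lie in a space of dimension at most $\binom{3N}N\le8^N$. So some nonzero polynomial $\Phi$ over $\mathbb F_p$, of degree at most $N$, satisfies $\Phi(z(u))=0$ as a formal polynomial. Choose $\Phi$ of least degree. It is nonconstant.

Some partial derivative $\partial\Phi/\partial z_{\mathbf i^*}$ is nonzero. Otherwise $\Phi=\Psi^p$, and $\Psi$ would be a relation of smaller degree. By minimality,
$$H(u)=\frac{\partial\Phi}{\partial z_{\mathbf i^*}}(z(u))$$
is a nonzero polynomial, and its degree is less than $dN$. Let $\mathbb K$ be the smallest extension of $\mathbb F_p$ with at least $dN$ elements. Fix values $u_{b,i}\in\mathbb K^n$ with $H(u)\ne0$.

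For each $b$, replace $u_{b,i^*_b}$ by $u_{b,i^*_b}+t_bx_b$. This increases $z_{\mathbf i}$ by
$$\sum_{\emptyset\ne I\subseteq\{b\,:\,i_b=i_b^*\}}\Big(\prod_{b\in I}t_b\Big)\,T\big(x_I,(u_{b,i_b})_{b\notin I}\big).$$
The set $I=[d]$ occurs only for $\mathbf i=\mathbf i^*$. Take the coefficient of $t_1\cdots t_d$ in the identity $\Phi(z)=0$. It expresses $H(u)\,T(x_1,\dots,x_d)$ as a $\mathbb K$-linear combination of products of contractions of $T$ by the $u_{b,i}$. Each product runs over a partition of $[d]$ into at least two blocks.

Divide by $H(u)$. Using an $\mathbb F_p$-basis of $\mathbb K$, write each $u_{b,i}$ as a $\mathbb K$-linear combination of $[\mathbb K:\mathbb F_p]$ vectors of $V$. Let $U$ consist of all these vectors, so that $|U|\le dm[\mathbb K:\mathbb F_p]=O(r\log2r)$. Expand by multilinearity, and apply to the coefficients an $\mathbb F_p$-linear map $\mathbb K\to\mathbb F_p$ sending $1$ to $1$. ∎

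The second lemma is a quantitative relative of the derivation argument in [ESS]. The bound is polynomial because each relation is removed using fewer than $d$ new vectors.

**Lemma 6.** *The form $T$ in Lemma 5 is generated by a free set of at most $(2r)^{O(1)}$ symmetric forms of arities $1,\dots,d-1$.*

*Proof.* Start with the set $\mathcal G$ of contractions from Lemma 5. We maintain the invariant that $T$, and every form that has ever belonged to $\mathcal G$, is generated by the current $\mathcal G$.

Suppose $\mathcal G$ is not free, and take a nontrivial relation on $[D]$ with $D$ least. Among monomials with nonzero coefficient in the relation, choose a block $I$ of largest size $\nu$, and let $g$ be its label. Write the relation as
$$\sum_{g'\in\mathcal G\text{ of arity }\nu}g'(x_I)\,H_{g'}(x_{[D]\setminus I})+E=0,$$
where $E$ collects the monomials that do not have $I$ as a block. By minimality of $D$, the form $H_g$ is nonzero. (If $I=[D]$, it is a nonzero scalar.) Fix $x_{[D]\setminus I}=v$ with $H_g(v)\ne0$.

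No block occurring in $E$ contains $I$, because all blocks have size at most $\nu$. So the substitution writes $g$ as a linear combination of

- other members of $\mathcal G$ of arity $\nu$, and
- products of forms of arity less than $\nu$, each a contraction of a member of $\mathcal G$ by vectors from $v$.

Delete $g$ from $\mathcal G$, and add those of the contractions just used that have never belonged to $\mathcal G$. A contraction that was deleted earlier is generated by members of arity less than $\nu$, and all of these remain. So $g$ is generated by the new set, and the invariant holds.

To bound the process, consider any finite initial segment of it. Let $n_\nu$ be the number of steps deleting a form of arity $\nu$. Let $U_\nu$ consist of $U$ and all vectors used in steps deleting forms of arity greater than $\nu$. Thus $U_{d-1}\subseteq\dots\subseteq U_1$.

Every form of arity $\nu$ that ever belongs to $\mathcal G$ is a contraction of $T$ by vectors from $U_\nu$. This is true initially. A new form of arity $\nu$ is obtained from an existing form of arity $\nu'\ge\nu$, whose vectors lie in $U_{\nu'}\subseteq U_\nu$, by contracting with vectors from $U_\nu$.

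There are therefore at most $|U_\nu|^{d-\nu}$ such forms. Since no form is deleted twice,
$$n_\nu\le|U_\nu|^{d-\nu},\qquad |U_\nu|\le|U|+d\sum_{\nu'>\nu}n_{\nu'} .$$
Downward induction on $\nu$ bounds all these quantities by $(2r)^{O(1)}$. So the process stops, at a free set of the claimed size. ∎

**Lemma 7.** *Let $S\in\mathcal P_d$, and suppose $T=D^dS\bmod p$ has partition rank at most $r$, where $r\ge1$. Then*
$$S=S_1+pS'+R,$$
*where $S_1$ is a sum of at most $(2r)^{O(1)}$ basic polynomials, $S'\in\mathcal P_d$ and $R\in\mathcal P_{d-1}$.*

*Proof.* Expand $T$ in monomials of the free set $\mathcal G$ from Lemma 6. The expansion is unique, and $T$ and all labels are symmetric. So its coefficients are constant on orbits under permutations of $[d]$. An orbit is determined by the number $\mu_g$ of blocks carrying each label $g$. There are at most $(|\mathcal G|+1)^d$ orbits.

For $g\in\mathcal G$ of arity $\nu_g$, use (F2) to choose $G_g\in\mathcal P_{\nu_g}$ with top form $g$ modulo $p$. For an orbit $\mu$, put
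$$P_\mu=\prod_g\binom{G_g}{\mu_g}.$$
We have $\sum_g\mu_g\nu_g=d$, and every $\nu_g<d$. Hence $P_\mu$ is basic. It is of the first kind if at least two labels occur, and of the second kind otherwise.

The homogeneous degree-$d$ part of $P_\mu$ is $\prod_g(G_g^{\rm top})^{\mu_g}/\mu_g!$, where $G_g^{\rm top}$ is the degree-$\nu_g$ part of $G_g$. Substitute $\sum_it_ih_i$ and take the coefficient of $t_1\cdots t_d$, working over $\mathbb Q$. Each labelled partition in the orbit arises $\prod_g\mu_g!$ times, which cancels the denominator. So $D^dP_\mu\bmod p$ is the sum of the monomials in the orbit.

Let $S_1$ be the sum of the $P_\mu$, each repeated between $0$ and $p-1$ times according to its coefficient in $T$. Then $D^d(S-S_1)\equiv0\pmod p$. By (F2), the degree-$d$ Newton coefficients of $S-S_1$ are divisible by $p$, as required. ∎

*Proof of Theorem 4.* We induct on the power $q$, under the weaker hypothesis that
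$$|\mathbb E\,\mathrm e(S/q+\rho)|\ge\beta$$
for some rational polynomial $\rho$ of degree less than $d$. The case $q=1$ is trivial.

For $q\ge p$, (F4) gives
$$\beta^{2^d}\le\Pr\big[D^dS(h_1,\dots,h_{d-1},\cdot)\equiv0\bmod q\big]\le\Pr\big[D^dS(h_1,\dots,h_{d-1},\cdot)\equiv0\bmod p\big].$$
If $d\ge2$, the Janzer–Milićević theorem and Lemma 7 give $S=S_1+pS'+R$, where $S_1$ is a sum of $s_1=O(\log^{O(1)}(1/\beta))$ basic polynomials. If $d=1$, the inequality forces $D^1S\equiv0\pmod p$, and we have such a decomposition with $S_1=0$.

By (F1), $\mathrm e(S_1/q)$ is a 1-bounded function of at most $2s_1$ members of $\mathcal P_{d-1}$ taken modulo $q^+$. Its Fourier expansion has at most $(q^+)^{2s_1}$ terms. Each is a phase of degree less than $d$, with a coefficient of modulus at most 1. So some rational polynomial $\rho'$ of degree less than $d$ satisfies
$$\Big|\mathbb E\,\mathrm e\Big(\frac{S'}{q/p}+\rho'\Big)\Big|\ge\beta\,(q^+)^{-2s_1}.$$
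By induction, $\operatorname{rk}_{q/p}(S')\le s'$ with $s'=O(\log^{O(1)}(1/\beta))$. Repeating each term $p$ times gives $\operatorname{rk}_q(pS')\le ps'$. Hence $\operatorname{rk}_q(S)\le s_1+ps'$. ∎

### A template for low rank

The algorithm uses Theorem 4 through one fixed integer-valued polynomial in $O(s)$ variables:
$$\Gamma_s(r)=r_0+\sum_{\nu=1}^{d-1}\sum_{j=1}^s r_{\nu,j}\,r'_{\nu,j}+\sum_{\ell\mid d,\ \ell\ge2}\ \sum_{j=1}^s\binom{r''_{\ell,j}}{\ell}.$$
Give $r_0,\ r_{\nu,j},\ r'_{\nu,j},\ r''_{\ell,j}$ the degree bounds $d-1,\ \nu,\ d-\nu,\ d/\ell$ respectively. All of these are less than $d$. A tuple $R$ of integer-valued polynomials is *admissible* if it obeys these bounds. The definitions and (F1) give the following.

- **(T1)** If $R$ is admissible, then $\Gamma_s(R)\in\mathcal P_d$.
- **(T2)** If $\operatorname{rk}_q(S)\le s$, then $S\equiv\Gamma_s(R)\pmod q$ for some admissible $R$.
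- **(T3)** The value $\Gamma_s(r)\bmod q$ depends only on $r\bmod q^+$.

## 4. Peeling

We use an $L^2$ form of peeling, which is the usual weak-regularity iteration [FK, TW].

Let $\mathcal F$ be a family of functions of modulus one, and let $\tau>0$. A *search* on a function $h$ returns some $\varphi\in\mathcal F$, a unit complex number $\zeta$ and a real number $v$ such that
$$\big|v-\operatorname{Re}\langle h,\zeta\varphi\rangle\big|\le\tau,\qquad v\ge\tfrac1{\sqrt2}\max_{\psi\in\mathcal F}|\langle h,\psi\rangle|-2\tau .\tag{2}$$

To *peel* a function $g$ with $|g|\le1$, start with $h=g$ and run a search. If $v<2\tau$, stop. Otherwise record $\varphi$, replace $h$ by $h-\tau\zeta\varphi$, and repeat. Stop in any case after $\lfloor\tau^{-2}\rfloor$ subtractions. Thus $|h|\le1+1/\tau$ throughout.

**Lemma 8.** *Suppose all searches satisfy (2).*

*(i) The final residual satisfies $|\langle h,\psi\rangle|\le6\tau$ for every $\psi\in\mathcal F$.*

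*(ii) If $\psi\in\mathcal F$ and $|\langle g,\psi\rangle|\ge7\tau$, then $|\langle\varphi,\psi\rangle|\ge\tau^2$ for some recorded $\varphi$.*

*Proof.* At each subtraction $\operatorname{Re}\langle h,\zeta\varphi\rangle\ge\tau$, so $\|h\|_2^2$ falls by at least $\tau^2$. If we reach the cap, then $\|h\|_2<\tau$. If we stop because $v<2\tau$, then (2) gives $|\langle h,\psi\rangle|<4\sqrt2\,\tau<6\tau$ for all $\psi\in\mathcal F$. This proves (i).

For (ii), part (i) gives
$$\tau\le|\langle g-h,\psi\rangle|\le\tau\sum_{\varphi\text{ recorded}}|\langle\varphi,\psi\rangle|,$$
and the sum has at most $\tau^{-2}$ terms. ∎

## 5. Optimizing over tuples of polynomials

A *score modulo $q$* is a function $F:(\mathbb Z/q)^n\times(\mathbb Z/q)^k\to[-1,1]$. A query at $x$ returns the whole table $F(x,\cdot)$. The *value* of a tuple $P=(P_1,\dots,P_k)$ of integer-valued polynomials is
$$\operatorname{val}_F(P)=\mathbb E_{x\in\mathbb Z^n}\,F\big(x\bmod q,\ P(x)\bmod q\big).$$
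Call a quantity *moderate* if, for some $C=C(p,d,q)$, it is at most
$$\exp\!\big(C(k+\log(1/\varepsilon))^C\big)\,\log^C(2n/\delta).$$

**Theorem 9.** *Fix $p$, $d\ge0$ and a power $q$ of $p$. There is a randomized algorithm whose input is query access to a score $F$ modulo $q$, degree bounds $0\le d_1,\dots,d_k\le d$, and $\varepsilon,\delta\in(0,1/2]$. It outputs a tuple in $\prod_j\mathcal P_{d_j}$ whose value, with probability at least $1-\delta$, is within $\varepsilon$ of the maximum over that set. It makes at most $Kn^d$ queries and takes time at most $Kn^{\max(1,2d)}$, where $K$ is moderate.*

We induct on $d$, for all powers $q$ at once. For $d=0$ there are only $q^k$ constant tuples modulo $q$. By Hoeffding's inequality, $O(\varepsilon^{-2}(k+\log(1/\delta)))$ random queries estimate all their values to within $\varepsilon/2$.

Now let $d\ge1$, and assume the theorem in degree $d-1$. Every subroutine call and every estimate below uses fresh randomness.

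### 5.1 A short serving list

**Lemma 10.** *Let $\theta,\delta\in(0,1/2]$. Given query access to $g:(\mathbb Z/q)^n\to\mathbb C$ with $|g|\le1$, one can compute a nonempty list $\mathcal L\subseteq\mathcal P_d$ of size $O(\theta^{-2})$ with the following property. For each fixed $P\in\mathcal P_d$ with $|\langle g,\mathrm e(P/q)\rangle|\ge\theta$, with probability at least $1-\delta$ some $Q\in\mathcal L$ satisfies*
$$\operatorname{rk}_q(P-Q)\le s,\qquad\text{where } s=s(\theta)=O(\log^{O(1)}(1/\theta)).$$
*The query and time bounds are those of Theorem 9 with $k=1$ and $\varepsilon=\theta$.*

*Proof.* Put $\tau=\theta/14$, and let $s$ be the bound of Theorem 4 for $\beta=\tau^2$, rounded up. We build lists $\mathcal L_i\subseteq\mathcal P_d(i)$, starting from $\mathcal L_0=\{0\}$.

**Stage $i$.** Let $\mathcal F_i$ consist of the phases $\mathrm e(S/q)$ on $\mathbb Z^i$ with
$$S(x)=Q(x_1,\dots,x_{i-1})+\Gamma_s(R(x))+\sum_{j=1}^d\binom{x_i}{j}W_j(x),\tag{3}$$
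where $Q\in\mathcal L_{i-1}$, $R$ is admissible and $W_j\in\mathcal P_{d-j}(i)$. By (T1), every such $S$ lies in $\mathcal P_d(i)$.

Draw $t=\lceil(2/\theta)\ln(2n/\delta)\rceil$ independent uniform suffixes $z\in\{0,\dots,q^+-1\}^{n-i}$. For $i=n$, use the empty suffix once. For each suffix, peel $g_z=g(\cdot,z)$ with respect to $\mathcal F_i$. Let $\mathcal L_i$ consist of $0$ and the polynomials of all recorded phases, stored by their Newton coefficients modulo $q$.

Then $|\mathcal L_i|\le t\tau^{-2}+1$. The output is $\mathcal L=\mathcal L_n$, which has size at most $\tau^{-2}+1$.

**Implementing a search.** The residual $h$ is $q^+$-periodic and bounded by $H=1+1/\tau$. For each $Q\in\mathcal L_{i-1}$ and each fourth root of unity $\zeta$, consider
$$(x,r,w)\mapsto\frac1H\operatorname{Re}\Big[h(x)\,\bar\zeta\ \mathrm e\Big(-\frac1q\Big(Q(x)+\Gamma_s(r)+\sum_{j=1}^d\binom{x_i}jw_j\Big)\Big)\Big].$$
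By (F1) and (T3), this is a score modulo $q^+$. It has $O(s)$ unknown polynomials, all with degree bounds less than $d$. Optimize it to accuracy $\tau/H$ by the inductive hypothesis.

For each resulting pair $(\varphi,\zeta)$, estimate $\operatorname{Re}\langle h,\zeta\varphi\rangle$ to within $\tau$ by sampling. Return the pair with the largest estimate $v$. Every complex number $c$ satisfies $\operatorname{Re}(\bar\zeta c)\ge|c|/\sqrt2$ for some fourth root of unity $\zeta$, so (2) holds.

Over all stages there are $O(nt^2\tau^{-4})$ calls and estimates. Divide a failure budget of $\delta/2$ equally among them.

**Correctness.** Fix $P$, and write $P_z=P(\cdot,z)$. At every stage,
$$\mathbb E_z\,|\langle g_z,\mathrm e(P_z/q)\rangle|\ge\theta .$$
So a random suffix has correlation at least $\theta/2=7\tau$ with probability at least $\theta/2$. Except with probability $ne^{-t\theta/2}\le\delta/2$, every stage draws such a suffix. Assume this happens and that all searches are correct.

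Put $P^{(i)}=P(x_1,\dots,x_i,0,\dots,0)$. We claim that for every $i$,
$$\operatorname{rk}_q(P^{(i)}-Q)\le s\quad\text{for some }Q\in\mathcal L_i .\tag{4}$$
This holds for $i=0$, since $P^{(0)}$ is constant.

Assume (4) for $i-1$, and let $z$ be a suffix drawn at stage $i$ with correlation at least $7\tau$. The polynomials $P_z$ and $P^{(i)}$ have the same homogeneous degree-$d$ part, so they differ by a member of $\mathcal P_{d-1}(i)$. The Newton expansion in $x_i$ gives
$$P^{(i)}=P^{(i-1)}+\sum_{j=1}^d\binom{x_i}jW_j,\qquad W_j\in\mathcal P_{d-j}.$$
By (4) for $i-1$ and (T2), $P_z$ is therefore congruent modulo $q$ to a polynomial of the form (3). That is, $\mathrm e(P_z/q)\in\mathcal F_i$.

Lemma 8(ii) now gives $Q'\in\mathcal L_i$ with
$$\big|\mathbb E\,\mathrm e\big((P_z-Q')/q\big)\big|\ge\tau^2 .$$
Theorem 4 yields $\operatorname{rk}_q(P_z-Q')\le s$, and hence $\operatorname{rk}_q(P^{(i)}-Q')\le s$. This proves (4) with the same $s$ at every stage. The case $i=n$ is the required property.

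**Cost.** The number of recursive calls is $n$ times a moderate quantity. Each has $O(s)$ unknowns and accuracy $\Omega(\theta^2)$, and the logarithm of its inverse failure probability is $O(\log(2n/\delta)+\log(1/\theta))$. Up to moderate factors, each call therefore makes $n^{d-1}$ queries and takes time $n^{\max(1,2d-2)}$.

Answering one of these queries requires one query to $g$, evaluation of $O(\tau^{-2})$ stored polynomials, and a table of moderate size. This takes time $n^d$ up to a moderate factor.

The Newton coefficients of (3) are computed from its values at the $O(n^d)$ points $a\ge0$ with $|a|\le d$. Each such value involves only $O(1)$ coefficients of each constituent polynomial. Each estimate needs a moderate number of samples.

Up to moderate factors, the totals are $n^d$ queries and $n^{2d}$ time. ∎

### 5.2 Completing the proof of Theorem 9

Split the unknown tuple as $(Y,Z)$, where $Y$ consists of the $k_0$ coordinates with degree bound exactly $d$. For the analysis, fix an optimal tuple $(Y^*,Z^*)$, with value $\mathrm{OPT}$. Expand
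$$F(x,y,z)=\sum_{\alpha,\beta}F_{\alpha,\beta}(x)\,\mathrm e\big((\alpha\cdot y+\beta\cdot z)/q\big).\tag{5}$$
There are $q^k$ terms, and $|F_{\alpha,\beta}|\le1$. One query to $F$ gives all the values $F_{\alpha,\beta}(x)$.

Put $\theta=\varepsilon/(4q^k)$. Call $(\alpha,\beta)$ *heavy* if
$$\big|\mathbb E_x\,F_{\alpha,\beta}(x)\,\mathrm e\big((\alpha\cdot Y^*(x)+\beta\cdot Z^*(x))/q\big)\big|\ge\theta .$$

**Step 1: compute lists.** Apply Lemma 10 to every $\overline{F_{\alpha,\beta}}$, with threshold $\theta$ and failure probability $\delta/(3q^k)$. Let $\mathcal L$ be the union of the lists, and put $s=s(\theta)$. Since $\beta\cdot Z^*\in\mathcal P_{d-1}$, the following holds with probability at least $1-\delta/3$:
$$\text{for every heavy }(\alpha,\beta)\text{ there is }Q\in\mathcal L\text{ with }\operatorname{rk}_q(\alpha\cdot Y^*-Q)\le s.\tag{6}$$

**Step 2: enumerate guesses.** A *guess* consists of an integer $0\le m\le k\log q$, vectors $\alpha_1,\dots,\alpha_m\in(\mathbb Z/q)^{k_0}$, and polynomials $Q_1,\dots,Q_m\in\mathcal L$.

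Given a guess, define $M:(\mathbb Z/q)^{k_0}\to(\mathbb Z/q)^m$ by $My=(\alpha_j\cdot y)_j$, and put
$$F_M(x,y,z)=\mathbb E_{c\in\ker M}F(x,y+c,z).$$
This depends on $y$ only through $My$. Take $m$ copies $r^1,\dots,r^m$ of the template variables, and put
$$u(x,r)=\big(Q_j(x)+\Gamma_s(r^j)\big)_{j\le m}\bmod q .$$
With $\Lambda=2^{d+2}$, define
$$F'(x,r,z)=\begin{cases}F_M(x,y,z)&\text{if }u(x,r)=My\text{ for some }y,\\-\Lambda&\text{if }u(x,r)\notin\operatorname{im}M.\end{cases}$$
By (F1) and (T3), $F'/\Lambda$ is a score modulo $q^+$. Its unknowns are admissible tuples $R^1,\dots,R^m$ and the tuple $Z$, so all degree bounds are less than $d$. By the inductive hypothesis, find $(R,Z)$ whose $F'$-value is within $\varepsilon/4$ of the maximum, with failure probability $\delta/3$.

**Step 3: form candidates.** For each guess, compute the Newton coefficient vectors $u_a$ of $U(x)=u(x,R(x))$. By (T1), $U$ has degree at most $d$. If some $u_a$ lies outside $\operatorname{im}M$, discard the guess. Otherwise choose integer vectors $y_a$ with $My_a=u_a$, and put $Y=\sum_ay_a\binom xa$. Add $(Y+c,Z)$ to the candidate set for every $c\in\ker M$.

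**Step 4: select.** Estimate the $F$-values of all candidates to within $\varepsilon/4$, with total failure probability $\delta/3$. Output the candidate with the largest estimate, or the zero tuple if there is none.

**Correctness.** Assume (6). Among the first components of heavy pairs, choose $\alpha_1,\dots,\alpha_m$ that generate the same subgroup as all of them. A greedy choice at least doubles the subgroup each time, so we may take $m\le k\log q$. Choose the $Q_j$ from (6). We analyse this guess, assuming that its recursive call succeeds.

Averaging over $\ker M$ keeps the terms of (5) for which $\alpha$ annihilates $\ker M$, and removes the others. All heavy terms are kept. Hence
$$\operatorname{val}_{F_M}(Y^*,Z^*)\ge\mathrm{OPT}-q^k\theta=\mathrm{OPT}-\varepsilon/4 .$$
By (T2), there are admissible tuples $R^*$ with $u(x,R^*(x))=MY^*(x)$ for all $x$. So the maximum $F'$-value is at least $\mathrm{OPT}-\varepsilon/4$. The tuple found in Step 2 therefore satisfies
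$$\operatorname{val}_{F'}(R,Z)\ge\mathrm{OPT}-\varepsilon/2>-3 .\tag{7}$$

Suppose $U(x)\notin\operatorname{im}M$ for some $x$. Apply (F3) to $U$ with values in $(\mathbb Z/q)^m/\operatorname{im}M$. It shows that the penalty is incurred on at least a $2^{-d}$ fraction of points. Then
$$\operatorname{val}_{F'}(R,Z)\le1-2^{-d}\Lambda=-3,$$
contradicting (7).

So all values of $U$, and hence all its Newton coefficients, lie in $\operatorname{im}M$. The guess is not discarded, and $MY=U$ everywhere. It follows that
$$\mathbb E_{c\in\ker M}\operatorname{val}_F(Y+c,Z)=\operatorname{val}_{F'}(R,Z)\ge\mathrm{OPT}-\varepsilon/2 .$$
Some candidate thus has value at least $\mathrm{OPT}-\varepsilon/2$, and Step 4 outputs one with value at least $\mathrm{OPT}-\varepsilon$. The total failure probability is at most $\delta$.

**Cost.** Put $L=k+\log(1/\varepsilon)$. Then $\log(1/\theta)=O(L)$, $s=O(L^{O(1)})$ and $|\mathcal L|\le\exp(O(L))$. Step 1 is within the claimed bounds by Lemma 10.

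There are $\exp(O(L^2))$ guesses. Each makes one call in degree $d-1$, with $O(L^{O(1)})$ unknowns and accuracy $\Omega(\varepsilon)$. A query to $F'$ needs one query to $F$, evaluation of the $Q_j$, and a table of moderate size.

Steps 3 and 4 take time $n^d$ up to a moderate factor, and use a moderate number of queries. This proves Theorem 9. ∎

## 6. Returning to $\mathbb F_p^n$

For $x\in\mathbb F_p^n$, let $\tilde x\in\{0,\dots,p-1\}^n$ be its representative. For $P\in\mathcal P_\nu$ and $y\in\mathbb Z^n$, define the *box restriction*
$$P^y(x)=P(\tilde x+py).$$

**Lemma 11.** *Modulo $q$, the function $P^y$ agrees with a polynomial in $\tilde x$ with integer coefficients, total degree at most $\nu$, and individual degrees less than $p$.*

*Proof.* Take the Newton expansion of $P(\cdot+py)\in\mathcal P_\nu$. A term $\binom{\tilde x}a$ with some $a_i\ge p$ vanishes on the box. In every other term the denominator $\prod_ia_i!$ is invertible modulo $q$. ∎

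For $\nu\le d$, this polynomial can be computed in time $O(n^{2d})$.

**Rounding.** Suppose a score $F$ depends on its first argument only modulo $p$. For a tuple $P$, put
$$v(y)=\mathbb E_{x\in\mathbb F_p^n}F(x,P^y(x)).$$
If $x$ is uniform and $y$ is uniform modulo $q^+/p$, then $\tilde x+py$ is uniform modulo $q^+$. Hence $\mathbb E_yv(y)=\operatorname{val}_F(P)$. Since $|v|\le1$, we have
$$\Pr_y\big[v(y)\ge\operatorname{val}_F(P)-\varepsilon/4\big]\ge\varepsilon/12 .$$

Apply Theorem 9 with accuracy $\varepsilon/2$ to obtain $P$. Sample $O(\varepsilon^{-1}\log(1/\delta))$ vectors $y$, estimate each $v(y)$ to within $\varepsilon/8$, and keep the best. Giving each of these three steps failure probability $\delta/3$ proves the following.

> **(R)** Within the bounds of Theorem 9, we can find a box restriction whose average score on $\mathbb F_p^n$ is at least the optimum over integer-valued tuples minus $\varepsilon$.

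*Proof of Theorem 2.* Take $q=p$, $k=1$, $d_1=d$ and $F(x,u)=\mathbf 1[w(x)=u]$. Every classical polynomial of degree at most $d$ lifts to a member of $\mathcal P_d$ whose value is its agreement with $w$. By Lemma 11, every box restriction is, modulo $p$, a classical polynomial of degree at most $d$. Apply (R). ∎

*Proof of Theorem 1.* Choose a set of $O(1/\varepsilon)$ unit complex numbers $\zeta$ that comes within $\varepsilon/4$ of every point of the unit circle.

**Classical phases.** For each $\zeta$, apply (R) with accuracy $\varepsilon/4$ to
$$F(x,u)=\operatorname{Re}\big(\zeta f(x)\,\mathrm e(-u/p)\big).$$
As in the proof of Theorem 2, one of the resulting classical phases has correlation at least $\mathrm{opt}-\varepsilon/2$. Estimate all their correlations to within $\varepsilon/4$ and output the best. The failure budget is divided equally among the calls and estimates.

**Non-classical phases.** We use two elementary facts from [TZ, Lemma 1.7].

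1. If $0\le a_i<p$ and $j\ge0$, the function $\tilde x_1^{a_1}\cdots\tilde x_n^{a_n}/p^{j+1}\bmod1$ is a non-classical polynomial of degree at most $|a|+j(p-1)$.
2. If $P:\mathbb F_p^n\to\mathbb R/\mathbb Z$ has degree at most $\nu$, then $pP$ has degree at most $\max(\nu-p+1,0)$.

Put $J=\lfloor(d-1)/(p-1)\rfloor$ and $q=p^{J+1}$. Use unknowns $P_j\in\mathcal P_{d-j(p-1)}$ for $0\le j\le J$, and the scores
$$F(x,u)=\operatorname{Re}\Big(\zeta f(x)\,\mathrm e\Big(-\sum_{j=0}^Ju_j/p^{j+1}\Big)\Big).$$
By Lemma 11 and fact 1, every box restriction gives a non-classical polynomial $\sum_jP_j^y/p^{j+1}$ of degree at most $d$.

Conversely, let $P$ be a non-classical polynomial of degree at most $d$. Subtracting a constant does not change its absolute correlation, so assume $P(0)=0$. Its pullback to $\mathbb Z^n$ has a Newton expansion with coefficients $c_a=\Delta^aP(0)\in\mathbb R/\mathbb Z$, for $1\le|a|\le d$.

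For each $a$, put $j=\lfloor(d-|a|)/(p-1)\rfloor\le J$. By fact 2, $p^{j+1}P$ has degree less than $|a|$, so $p^{j+1}c_a=0$. Also $|a|\le d-j(p-1)$. Grouping the terms by $j$ therefore writes the pullback as
$$\sum_{j=0}^JP_j/p^{j+1}\bmod1,\qquad P_j\in\mathcal P_{d-j(p-1)} .$$
So the optimization includes every non-classical phase up to a constant factor. We finish as in the classical case. ∎

*Proof of Corollary 3.* Part (b) is Theorem 1 with $\varepsilon=\eta/2$.

For (a), peel $f$ with $\mathcal F=\mathcal C$ and $\tau=\varepsilon/6$. To implement a search, put $H=1+1/\tau$ and apply Theorem 1 to $h/H$ with accuracy $\tau/H$, obtaining $\varphi$. Estimate $\langle h,\varphi\rangle$ to within $\tau$, and write the estimate as $v\zeta$ with $v\ge0$ and $|\zeta|=1$. This satisfies (2).

There are $O(\varepsilon^{-2})$ searches, among which we divide the failure budget. The decomposition has at most $\tau^{-2}$ coefficients, each of modulus $\tau$. Lemma 8(i) gives the bound on the residual. ∎
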